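# Stable minimal surfaces bounded by a line: counterexamples and a classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that a complete, embedded, stable minimal surface in $\mathbb R^3$ bounded by a straight line is a half-plane, half of Enneper's surface, or half of the helicoid. We disprove this with a one-parameter family of properly embedded, area-minimizing examples. We then show that, among orientable surfaces of finite topology, this family is exactly what the conjectured list omits. No assumption on properness, curvature or area growth is needed. We also classify the immersed stable examples of finite topology.

## 1. Introduction

Let $L$ be the $x_3$-axis. A *surface bounded by $L$* is a minimal immersion $X:\Sigma\to\mathbb R^3$ of a connected orientable surface, smooth up to the boundary and metrically complete, that maps $\partial\Sigma$ diffeomorphically onto $L$. It is *embedded* if $X$ is injective. Write $\Sigma^\circ$ for the interior, $N$ for the unit normal and $K$ for the Gauss curvature. The surface is *stable* if
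$$B(\varphi,\varphi):=\int_\Sigma |\nabla\varphi|^2-2|K|\varphi^2\ \ge 0$$
for all compactly supported Lipschitz $\varphi$ vanishing on $\partial\Sigma$.

By Schwarz reflection, $X$ extends to a complete minimal immersion of the double $M$ of $\Sigma$. Recall that $M$ is *parabolic* if there are compactly supported Lipschitz functions $\eta_j$, eventually equal to $1$ on each compact set, with $\int|\nabla\eta_j|^2\to0$.

### Previous results

Complete orientable stable minimal surfaces without boundary are planes [dCP, FS, Po]. With boundary $L$, the half-plane and the half-helicoid minimize area, and White [W] proved that half of Enneper's surface does too. Pérez [P] settled a conjecture of White by proving that a properly embedded stable surface bounded by $L$ with *quadratic area growth* is a half-plane or a half-Enneper surface. To my knowledge, this is the strongest previous classification. The statement without a growth hypothesis was conjectured by Pérez, Ros and White; see the open problems in [MP].

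**Conjecture.** A complete, embedded, stable minimal surface bounded by a straight line is a half-plane, half of Enneper's surface, or half of the helicoid.

### New results

**Theorem 1.** *For $0\le b<1$ put $c=\sqrt{1-b^2}$ and*
$$X_b(x,y)=\big(c\sin x\sinh y,\ \ by-\cos x\sinh y,\ \ x-b\sin x\cosh y\big),\qquad y\ge0 .$$
*Then $X_b$ is a proper embedding onto an area-minimizing, hence stable, surface $\mathcal T_b$ bounded by $L$. No two of these surfaces are similar. The surface $\mathcal T_0$ is the half-helicoid, and every $\mathcal T_b$ with $b>0$ is a counterexample to the Conjecture.*

The doubles of the $\mathcal T_b$ are the classical surfaces of Thomsen [T]. The point of Theorem 1 is that their halves are embedded and minimizing.

**Theorem 2.** *Let $\Sigma$ be an embedded stable surface bounded by $L$. Suppose that $\Sigma$ has finite topology, or that its double is parabolic. Then $\Sigma$ is similar to a half-plane, the half-Enneper surface, or some $\mathcal T_b$.*

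Quadratic area growth implies parabolicity, and the $\mathcal T_b$ have cubic area growth. So Theorem 2 contains Pérez's theorem.

For an entire function $E$, write $E^*(z)=\overline{E(\bar z)}$. Call $E$ *admissible* if:

1. $E$ has no real zeros, and $|E^*|<|E|$ on $\{\operatorname{Im}z>0\}$;
2. $|E(x+iy)|$ is nondecreasing in $y\ge0$ for every $x$;
3. $\int_0^\infty|E(x)|^2dx=\int_{-\infty}^0|E(x)|^2dx=\infty$.

The first two conditions place $E$ in the Pólya class [dB].

**Theorem 3.** *For a nonflat stable surface $\Sigma$ bounded by $L$, not necessarily embedded, the following are equivalent.*

*(a) $\Sigma$ has finite topology.*

*(b) $M$ is parabolic.*

*(c) $N_3$ has no zero in $\Sigma^\circ$.*

*(d) Up to an isometry of $\mathbb R^3$, $\Sigma$ is the half-plane $\{\operatorname{Im}z\ge0\}$ immersed by*
$$X=\operatorname{Re}\int\Big(\tfrac12(E^2-E^{*2}),\ \tfrac i2(E^2+E^{*2}),\ EE^*\Big)dz \tag{1}$$
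*for an admissible $E$.*

*Conversely, every admissible $E$ defines a nonflat stable surface bounded by $L$.*

Every nonconstant polynomial with all zeros in the open lower half-plane is admissible. The choice $E=z+i$ gives the half-Enneper surface. For
$$E=e^{-iz/2}-ae^{iz/2},\qquad 0\le a<1, \tag{2}$$
the integrand in (1) is $(1+a^2)\big(-ic\sin z,\ i(\cos z-b),\ 1-b\cos z\big)$ with $b=2a/(1+a^2)$. This gives a dilate of $\mathcal T_b$.

We do not decide whether stable surfaces of infinite topology bounded by $L$ exist.

### Method

Our argument shares its broad outline with that of Bernstein and Breiner [BB]. They find the conformal type of an end of infinite total curvature from the spiraling of its sheets, as recorded by the logarithm of the Gauss map $g$. They then use embeddedness to constrain the Weierstrass data.

The Colding–Minicozzi structure theory used in [BB] is unavailable here, because $M$ need not be embedded. Stability replaces it. In §3 we find the conformal type using two variables: the logarithm of the distance to $\partial\Sigma$, and a curvature integral that plays the role of the number of turns. In §4 the strict monotonicity of $\operatorname{Im}\log g$ along $L$, our form of strict spiraling, shows that $\Sigma^\circ$ is a single multivalued graph. In §5 embeddedness and a Liouville argument force the separation between its sheets to be constant.

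We use two standard results.

**(S)** [S] There is a constant $C_0$ such that $|K|\le C_0\operatorname{dist}(\cdot,\partial\Sigma)^{-2}$ on every complete orientable stable minimal surface $\Sigma$ with boundary in $\mathbb R^3$.

**(O)** [O, §9] Let $\omega$ be a holomorphic one-form without zeros on a punctured disc. If every path tending to the puncture has infinite $|\omega|$-length, then $\omega$ is meromorphic at the puncture.

## 2. Proof of Theorem 1

The components of $X_b$ are harmonic, and direct computation gives
$$\partial_xX_b\cdot\partial_yX_b=0,\qquad |\partial_xX_b|=|\partial_yX_b|=\cosh y-b\cos x\ge1-b,$$
$$|N_3|=\frac{c\sinh y}{\cosh y-b\cos x}. \tag{3}$$
Also $X_b(x,0)=(0,0,x-b\sin x)$. So $X_b$ is a surface bounded by $L$.

*Embeddedness.* Fix $(x_1,x_2)\ne0$. The function
$$y\longmapsto \sinh y-\big|(x_1/c,\ x_2-by)\big|$$
increases strictly from a negative value to $+\infty$, because $\cosh y>b$. Hence $(x_1,x_2)$ is the horizontal projection of $X_b(x,y)$ for exactly one $y>0$ and exactly one $x$ modulo $2\pi$. Since
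$$X_b(x+2\pi,y)=X_b(x,y)+2\pi e_3,$$
these points are distinct. On the surface we have $|(x_1/c,x_2)|\ge(1-b)\sinh y$, so interior points miss $L$. Thus $X_b$ is injective. The same inequality shows that a bound on $X_b$ bounds $y$, and then $x$. So $X_b$ is proper.

*Minimization.* By the preceding paragraph and (3), the vertical translates of $\mathcal T_b\setminus L$ foliate $\mathbb R^3\setminus L$. Their oriented unit normals form a smooth vector field $Z$, which is divergence free because the leaves are minimal. The boundary of the $\varepsilon$-tube about $L$ has area $O(\varepsilon)$ in each compact set. Hence $\operatorname{div}Z=0$ in the sense of distributions on all of $\mathbb R^3$.

The mollifications $Z_\varepsilon$ are therefore divergence free, satisfy $|Z_\varepsilon|\le1$, and converge to $Z$ off $L$. Let $D$ be a compact piece of $\mathcal T_b$, and let $D'$ be any compactly supported integral current with the same boundary. The fluxes of $Z_\varepsilon$ through $D$ and $D'$ agree, so
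$$\operatorname{area}(D)=\lim_{\varepsilon\to0}\int_DZ_\varepsilon\cdot N\le\operatorname{mass}(D').$$

*Distinctness.* By (3), $|N_3|\to c$ as the distance to $L$ tends to infinity. Hence $b$ is a similarity invariant. Clearly $\mathcal T_0$ is the half-helicoid bounded by its axis. The conormal of $\mathcal T_b$ along $L$ is parallel to $(c\sin x,\,b-\cos x,\,0)$ and makes infinitely many turns. This does not happen along a line in a plane, a line in Enneper's surface, or a ruling of the helicoid. ∎

## 3. The conformal type

**Proposition 4.** *If $\Sigma$ is a stable surface of finite topology bounded by $L$, then $M$ is conformally a compact Riemann surface with finitely many punctures. In particular, $M$ is parabolic.*

Throughout this section $\Sigma$ satisfies these hypotheses. Let $t=\operatorname{dist}(\cdot,\partial\Sigma)$, and parametrize the geodesic $\partial\Sigma$ by $s=x_3$. Let $\ell(s)\in(0,\infty]$ be the time up to which the normal geodesic from $s$ minimizes the distance to $\partial\Sigma$. Off the cut locus, which is a closed null set, the metric is
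$$dt^2+J(s,t)^2ds^2,\qquad 0\le t<\ell(s),$$
where $J_{tt}=|K|J$, $J(s,0)=1$ and $J_t(s,0)=0$.

Thus $J\ge1$ is convex in $t$. In particular there are no focal points, so each cut point is joined to $\partial\Sigma$ by at least two minimizing segments. By (S), the function $q=tJ_t/J$ satisfies $tq_t\le q-q^2+C_0$, and it vanishes at $t=0$. Hence, for a constant $C_1$,
$$0\le J_t/J\le C_1/t. \tag{4}$$

**Lemma 5.** *There is an interval $I\ni0$, possibly unbounded, whose interior contains $\{\ell<\infty\}$ and for which*
$$\int_IJ_t\big(s,\min(1,\ell(s))\big)\,ds<\infty .$$

*Proof.* The integrand is locally bounded. By symmetry, it suffices to prove integrability near $+\infty$ when $\{\ell<\infty\}$ is unbounded above.

Choose $s_n\to\infty$ with $\ell(s_n)<\infty$ and with distinct cut points. The segment from $s_n$ to its cut point, followed by a second minimizing segment back to $\partial\Sigma$, is an embedded arc $\Gamma_n$. It is orthogonal to $\partial\Sigma$ at both ends and has at most one corner. These arcs are pairwise disjoint. By Gauss–Bonnet and $K\le0$, none of them cuts off a disc.

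A surface of finite topology carries only finitely many disjoint, pairwise nonparallel essential arcs. So, after passing to a subsequence, $\Gamma_1$ and $\Gamma_n$ bound a compact rectangle $D_n$ together with two intervals of $\partial\Sigma$. This rectangle has four right angles and at most two other corners. Gauss–Bonnet gives $\int_{D_n}|K|\le2\pi$.

One of the two intervals, say $I_n$, joins an endpoint of $\Gamma_1$ to $s_n$. A normal geodesic from an interior point of $I_n$ cannot meet $\Gamma_1\cup\Gamma_n$ before its cut time, so it stays in $D_n$ until then. Since $J_t(s,t)=\int_0^t|K|J$, the integral over $I_n$ is at most $2\pi$. Let $n\to\infty$. ∎

The next lemma is a localized form of Pogorelov's area estimate [Po]; see also [CM].

**Lemma 6.** *Let $F\ge0$ be locally Lipschitz, and suppose that $F\,(R-t)_+$ has compact support in $\Sigma^\circ$. Then*
$$\frac1{R^2}\int_{t<R}F^2\le C\int_{t<R}\Big(1-\frac tR\Big)^2\Big(|\nabla F|^2+\frac{F|\nabla F|}t\Big).$$

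*Proof.* Put $\psi=(R-t)_+$. Integrate by parts along each normal geodesic, up to time $\min(R,\ell(s))$. The terms at the upper endpoint are nonnegative, so
$$\int J_{tt}\psi^2F^2dt\ge2\int J_t\psi F^2dt-2\int J_t\psi^2FF_t\,dt,$$
$$\int J_t\psi F^2dt\ge\int JF^2dt-2\int J\psi FF_t\,dt.$$
Integrate in $s$ and insert the result into $B(\psi F,\psi F)\ge0$. With area integrals over $\{t<R\}$, this gives
$$3\int F^2\le6\int\psi FF_t+4\int\frac{J_t}J\psi^2FF_t+\int\psi^2|\nabla F|^2 .$$
Now use $6\psi FF_t\le F^2+9\psi^2F_t^2$ and (4). ∎

**Lemma 7.** *Let $f:\Sigma\to[0,1]$ be smooth, vanish near $\partial\Sigma$, and have finite Dirichlet integral. Then $f$ is a pointwise limit of Lipschitz functions $0\le f_T\le f$ that have compact support and uniformly bounded Dirichlet integrals.*

*Proof.* Let $T$ be large and put $\tau=e^{-T}$. Constants $C$ may depend on $\Sigma$ and $f$, but not on $T$. Fix a smooth $\Lambda:\mathbb R\to[0,1]$ equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$.

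*Step 1: a cutoff along the boundary.* Define
$$m(s)=J_t\big(s,\min(\tau,\ell(s))\big),\qquad \mu(s)=\int_0^sm\,\mathbf 1_{\mathbb R\setminus I},\qquad \xi=\Lambda(\mu(s)/T).$$
The function $\xi$ equals $1$ near the cut locus, so it is locally Lipschitz on $\Sigma$. By Lemma 5 and the definition of $\mu$,
$$\int_{\{\xi\ne0\}}m\,ds\le CT. \tag{5}$$
Convexity of $J$ and (4) give
$$\tfrac12\,tm\le J\le(t/\tau)^{C_1}(1+\tau m)\qquad\text{for }2\tau\le t<\ell(s). \tag{6}$$
On $P=\{2\tau\le t\le e^T\}$ we therefore have
$$\int_P|\nabla\xi|^2=\iint\frac{\xi_s^2}J\,dt\,ds\le\frac C{T^2}\int_{\{\xi\neq0\}}m\,ds\int_{2\tau}^{e^T}\frac{dt}t\le C .$$

Since $|x_3-s|\le t$, the set $P\cap\{|x_3|\le S\}$ is compact. By (5) and (6), its part where $\xi\ne0$ has area at most $C_T(1+S)$, with $C_T$ independent of $S$. Also $|\nabla\Lambda(x_3/S)|\le C/S$. So we can choose $S\ge T$ so large that $H=f\,\xi\,\Lambda(x_3/S)$ satisfies
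$$\int_P|\nabla H|^2\le C. \tag{7}$$

*Step 2: the inner layer.* Let $P_0=\{2\tau\le t\le4\tau\}$. By (6),
$$\int_{P_0}\frac{H^2}{t^2}\le C\iint\frac{f^2}{t^2}\,dt\,ds+C\int_{\{\xi\ne0\}}m\,ds\le CT. \tag{8}$$
For the last inequality we used (5), $J\ge1$, and Hardy's inequality $\int_0^\ell f^2t^{-2}dt\le4\int_0^\ell f_t^2dt$ on each normal geodesic.

*Step 3: all scales.* Let $F=\lambda(t)H$, where $\lambda=0$ for $t\le2\tau$, $\lambda=1$ for $t\ge4\tau$, and $\lambda$ is linear in between. Put
$$A=\int F^2\,(t^{-2}-e^{-2T})_+<\infty .$$
On $P$ we have $|\nabla F|\le|\nabla H|+2Ht^{-1}\mathbf 1_{P_0}$. For $t<R\le e^T$ we have $(1-t/R)^4t^{-2}\le t^{-2}-e^{-2T}$. Lemma 6, (7), (8) and Cauchy–Schwarz now give
$$R^{-2}\int_{t<R}F^2\le C\big(T+\sqrt A\big).$$
Integrating against $dR/R$ over $(\tau,e^T)$ yields $A\le CT(T+\sqrt A)$. Hence $A\le CT^2$.

*Step 4.* Set $f_T=H\,\Lambda(T^{-1}\log t)$. Its support is a compact subset of $\{e^{-T/2}\le t\le e^{T/2}\}$. There $F=H$ and $t^{-2}\le2(t^{-2}-e^{-2T})$. Consequently
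$$\int|\nabla f_T|^2\le C+CA/T^2\le C.$$
For fixed $s$, $\mu(s)$ stays bounded as $T\to\infty$. So $f_T\to f$ pointwise. ∎

*Proof of Proposition 4.* The double $M$ has finite topology. Suppose one of its ends is not conformally a punctured disc. Then it is an annulus $\{1<|z|<R_0\}$ with ideal boundary $\{|z|=1\}$.

Some point $z_0$ of this circle is not a limit of points of $\partial\Sigma$. This is clear if $\partial\Sigma$ does not diverge into the end. Otherwise, the anticonformal involution of $M$ fixing $\partial\Sigma$ preserves the end, and it extends to the circle by Schwarz reflection. It reverses the orientation of the circle, so it fixes only two points there. Any other point serves as $z_0$.

For small $\varepsilon$, the set $U=\{|z|>1,\ |z-z_0|<\varepsilon\}$ misses $\partial\Sigma$. By symmetry we may assume $U\subset\Sigma^\circ$. Let $f$ be the restriction to $U$ of a smooth bump function supported in $\{|z-z_0|<\varepsilon/2\}$ and equal to $1$ near $z_0$. Extend $f$ by zero to $\Sigma$.

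The Dirichlet integral is conformally invariant, so Lemma 7 applies and gives $f\in H^1_0(U)$. This is impossible, since $f$ has nonzero trace on $\{|z|=1\}$. ∎

## 4. The multivalued graph, and the proof of Theorem 3

Proposition 4 is the implication (a)⇒(b).

**Proof that (b)⇒(c).** This is a standard argument; compare [BCN]. The function $v=N_3$ is bounded, solves $\Delta v+2|K|v=0$, and vanishes on $\partial\Sigma$. Hence
$$B(|v|\eta_j,|v|\eta_j)=\int v^2|\nabla\eta_j|^2\to0.$$
Cauchy–Schwarz for the nonnegative form $B$ gives $B(|v|,\varphi)=0$ for all $\varphi\in C_c^\infty(\Sigma^\circ)$. So $|v|$ solves the same equation. By the strong maximum principle, either $v$ has no interior zero or $v\equiv0$. In the second case the Gauss map is not open, so it is constant and $\Sigma$ is flat. ∎

Now assume (c). Use the Weierstrass representation
$$X=\operatorname{Re}\int\big(\tfrac12(g^{-1}-g),\ \tfrac i2(g^{-1}+g),\ 1\big)\,dh,$$
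with the orientation chosen so that $|g|<1$ on $\Sigma^\circ$. Then $|g|=1$ on $\partial\Sigma$ and $|g|>1$ on $M\setminus\Sigma$. Put $\omega=dh/(2g)$ and $\Pi=x_1-ix_2$. The induced length element is $(1+|g|^2)|\omega|$, and
$$d\Pi=\omega-\overline{g^2\omega}.$$
Thus $|\omega|$ is a complete flat metric on $\Sigma$, within a factor $2$ of the induced one. Along a flat geodesic on whose velocity $\omega$ takes the value $e^{i\alpha}$,
$$\big(\operatorname{Re}(e^{-i\alpha}\Pi)\big)'\ge1-|g|^2>0\quad\text{in }\Sigma^\circ. \tag{9}$$
This is the computation behind Krust's theorem on conjugate graphs. Since $\Pi=0$ on $\partial\Sigma$, it shows that **no flat geodesic segment in $\Sigma^\circ$ has both endpoints on $\partial\Sigma$.**

From now on, $s$ denotes positively oriented *flat* arclength on $\partial\Sigma$. Let $e^{i\gamma(s)}$ be the value of $\omega$ on the flat inner unit normal, with $\gamma$ continuous. Then $\omega(\partial_s)=-ie^{i\gamma}$, and $d\Pi(\partial_s)=0$ gives
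$$g^2=-e^{-2i\gamma}\quad\text{on }\partial\Sigma. \tag{10}$$
By Hopf's lemma for $\log|g|$, the function $\operatorname{Im}\log g$ has positive derivative along $\partial\Sigma$. Hence $\kappa:=-\gamma'>0$.

**Lemma 8.** *Assume (c).*

*(i) The flat normal exponential map is a diffeomorphism $\mathbb R\times[0,\infty)\to\Sigma$. In these coordinates $(s,t)$,*
$$\omega=e^{i\gamma(s)}\big(dt-i(1+\kappa(s)t)\,ds\big). \tag{11}$$

*(ii) $\Pi\ne0$ on $\Sigma^\circ$. There is a continuous $\theta:\Sigma\to\mathbb R$ with $\Pi=|\Pi|e^{i\theta}$, $\theta(s,0)=\gamma(s)$, and $|\theta(s,t)-\gamma(s)|<\pi/2$.*

*(iii) The map $w=\log|\Pi|+i\theta$ is a diffeomorphism from $\Sigma^\circ$ onto an open set $\mathcal D\subset\mathbb C$.*

*Proof.* (i) Normal geodesics never return to $\partial\Sigma$, so they exist for all time. The pullback of $\omega$ is (11), which defines a complete metric since $\kappa>0$. The exponential map is then a local isometry of complete surfaces, taking interior to interior and boundary to boundary. It is therefore a covering. It has one sheet, because it is bijective on the boundary.

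(ii) By (9), $\operatorname{Re}(e^{-i\gamma(s)}\Pi(s,t))>0$ for $t>0$. By (10), $\Pi/t$ extends smoothly to $t=0$ with value $2e^{i\gamma(s)}$. This proves (ii).

(iii) Since $|g|<1$, the map $w$ is a local diffeomorphism. Join distinct points $p,p'\in\Sigma^\circ$ by a shortest path for the flat metric. It is straight in the interior, and tangent to $\partial\Sigma$ wherever it meets it. If it misses $\partial\Sigma$, then $\Pi(p)\ne\Pi(p')$ by (9).

Otherwise, since no interior segment joins two boundary points, the path consists of a segment, a possibly trivial boundary arc, and another segment. After exchanging $p$ and $p'$ if necessary, it runs along the boundary in the direction of increasing $\gamma$, say from $\gamma_0$ to $\gamma_1\ge\gamma_0$.

The last segment has direction $ie^{i\gamma_1}$, so (9) gives $\sin(\theta-\gamma_1)>0$ along it. By continuity of $\theta$, we get $\theta(p')>\gamma_1$. The first segment, traversed backwards, has direction $-ie^{i\gamma_0}$, and the same argument gives $\theta(p)<\gamma_0$. Hence $w(p)\ne w(p')$. ∎

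Part (i) proves (c)⇒(a), and (d)⇒(a) is trivial.

**Proof that (a)–(c) imply (d).** By Lemma 8(i), $M$ is simply connected. It is also parabolic, so we may take $M=\mathbb C$ and $\Sigma=\{\operatorname{Im}z\ge0\}$. After reflecting in a horizontal plane if necessary, $dh/dz>0$ on $\mathbb R$.

The zeros of $\omega$ are the poles of $g$, with doubled order. So $\omega=\frac12E^2dz$ with $E$ entire and zero-free on $\Sigma$. On $\mathbb R$ we have $gE^2=dh/dz>0$ and $|g|=1$, so $gE^2=|E|^2$ there. Thus
$$g=E^*/E,\qquad dh=EE^*dz.$$
This gives (1) and condition 1. Condition 3 holds because $X(\mathbb R)=L$.

For condition 2, write $\omega=e^{\phi(z)}dz$ on $\Sigma$. We must show that $\operatorname{Im}\phi'\le0$. In (11), replace $\gamma$ by a smooth nonincreasing function $\gamma_n$ that equals $\gamma$ on $[-n,n]$ and is constant near $\pm\infty$, and replace $\kappa$ by $-\gamma_n'$. The resulting closed form $\omega_n$ defines a complete flat metric on $\mathbb R\times[0,\infty)$ with quadratic area growth. This surface is therefore conformally a closed half-plane $\{\operatorname{Im}z_n\ge0\}$.

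Write $\omega_n=e^{\phi_n(z_n)}dz_n$. On the real axis, $\operatorname{Im}\phi_n'\le0$, with equality outside a compact set. By reflection, $|\omega_n|$ extends to a flat metric on a punctured neighborhood of $\infty$ that is complete at $\infty$. There
$$\operatorname{Re}\phi_n=\beta\log|z_n|+\operatorname{Re}h_n,$$
with $\beta\in\mathbb R$ and $h_n$ holomorphic. Apply (O) to $z_n^ke^{h_n}dz_n$ for an integer $k\ge\beta$. It follows that $\phi_n'=O(1/|z_n|)$. The maximum principle then gives $\operatorname{Im}\phi_n'\le0$ on the whole half-plane.

On $\{|s|<n\}$, $z_n$ is a holomorphic function of $z$. Normalize it by a real affine map so that $z_n(i)=i$. The functions $\operatorname{Im}z_n$ are positive and harmonic on half-discs exhausting $\Sigma$, and they vanish on the diameters. By the Poisson formula they converge locally uniformly to $\operatorname{Im}z$. Hence $z_n\to z$, and $\operatorname{Im}\phi'\le0$ follows in the limit.

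**The converse.** Let $E$ be admissible. Then (1) is a minimal immersion with length element
$$\tfrac12(|E|^2+|E^*|^2)\,|dz|\ \ge\ \tfrac12|E(\operatorname{Re}z)|^2\,|dz|.$$
It is complete by condition 3. On $\mathbb R$ we have $dX=(0,0,|E|^2dx)$, so after a translation it maps $\mathbb R$ diffeomorphically onto $L$. Its Jacobi field $N_3$ vanishes exactly on the boundary. Hence it is nonflat, and it is stable because it has a Jacobi field without interior zeros [FS]. This proves Theorem 3. ∎

## 5. Proof of Theorem 2

If $\Sigma$ is flat, then $M$ is a plane and $\Sigma$ is a half-plane. Otherwise Theorem 3 and Lemma 8 apply, and we keep their notation.

Let $\mathcal C$ be the $w$-plane with the flat metric $|de^w|$, that is, the universal cover of the punctured horizontal plane. Gradients $D$ and integrals on $\mathcal C$ refer to this metric. By Lemma 8, $\Sigma^\circ$ is the graph of a solution $u$ of the minimal surface equation on $\mathcal D\subset\mathcal C$. Set
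$$\mathcal O=\{w\in\mathcal D:\ w+2\pi i\in\mathcal D\}.$$
Embeddedness implies that the separation $u(w+2\pi i)-u(w)$ has no zero in $\mathcal O$.

**Lemma 9.** *The separation is locally constant on $\mathcal O$.*

*Proof.* We use the flux comparison of Collin and Krust [CK]. An additional intrinsic cutoff removes the need for any information about $\partial\mathcal O$.

Let $\Omega$ be a component of $\mathcal O$. Label the functions $u(w)$ and $u(w+2\pi i)$ as $u_1,u_2$ so that $\delta=u_2-u_1>0$ on $\Omega$. Let $p_j(w)\in\Sigma^\circ$ be the corresponding points, and put
$$W_j=\sqrt{1+|Du_j|^2},\qquad n_j=\frac{(-Du_j,1)}{W_j},\qquad V=\frac{Du_2}{W_2}-\frac{Du_1}{W_1}.$$
Then $\operatorname{div}V=0$, and
$$Q:=V\cdot D\delta=\tfrac12(W_1+W_2)|n_2-n_1|^2,\qquad |V|^2\le Q\le2(W_1+W_2). \tag{12}$$

Let $\rho_j(w)$ be the distance, in the induced metric of $\Sigma$, from $p_j(w)$ to the boundary point $s=0$. Put $\rho=\rho_1+\rho_2$. View $D\rho_j$ as a horizontal vector in $\mathbb R^3$. Its component tangent to the graph of $u_j$ has length at most $1$, so its component along $n_j$ has length at most $W_j$. Since $|(n_2-n_1)\cdot n_j|=\frac12|n_2-n_1|^2$, we get
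$$|V\cdot D\rho_j|\le2+\tfrac12W_j|n_2-n_1|^2 .$$
Adding these inequalities gives
$$|V\cdot D\rho|\le4+Q\quad\text{almost everywhere}. \tag{13}$$

Fix a compactly supported Lipschitz function $\eta:\mathcal C\to[0,1]$, and let
$$\Omega_S=\{w\in\Omega\cap\operatorname{supp}\eta:\ \rho(w)\le S\}.$$
This is a compact subset of $\Omega$. Indeed, along any sequence in $\Omega_S$, the points $p_1$ and $p_2$ subconverge by completeness. Their limits are interior points, since $|\Pi|$ is bounded below on $\operatorname{supp}\eta$. So the limiting $w$ lies in $\mathcal O$, and hence in $\Omega$.

Next we bound the area of $p_j(\Omega_S)$ in the coordinates (11). A point $(s,t)$ of this set has $t\le S$. Its foot $(s,0)$ is within induced distance $3S$ of $(0,0)$, so $|s|\le3S$ because $L$ is straight. By Lemma 8(ii), $|\gamma(s)|\le C_\eta$. The induced area element is at most $4(1+\kappa t)\,ds\,dt$, and $\kappa=-\gamma'$. So the area is at most $C_\eta S^2$, and (12) gives
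$$\int_{\Omega_S}Q\le C_\eta S^2. \tag{14}$$

For $0<\varepsilon<\frac12$ set $\chi=(e^{-\varepsilon\rho}-e^{-\varepsilon S})_+$ and $Y=\int_\Omega\eta^2e^{-\delta}\chi Q$. Test $\operatorname{div}V=0$ with $\eta^2e^{-\delta}\chi$. By (12)–(14),
$$
\begin{aligned}
Y&=2\int_\Omega\eta e^{-\delta}\chi\,V\cdot D\eta-\varepsilon\int_{\Omega_S}\eta^2e^{-\delta}e^{-\varepsilon\rho}\,V\cdot D\rho\\
&\le\tfrac12Y+2\int_{\mathcal C}|D\eta|^2+4\varepsilon\operatorname{area}(\operatorname{supp}\eta)+\varepsilon Y+C_\eta S^2e^{-\varepsilon S}.
\end{aligned}
$$
Absorb the terms containing $Y$. Let $S\to\infty$, and then let $\varepsilon\to0$. Monotone convergence gives
$$\int_\Omega\eta^2e^{-\delta}Q\le4\int_{\mathcal C}|D\eta|^2 .$$
The right side is conformally invariant, and $\mathcal C$ is conformally $\mathbb C$, which is parabolic. Hence $Q\equiv0$, so $Du_1=Du_2$. ∎

We now determine the Weierstrass data.

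**Case 1: $\mathcal O$ is empty.** The map $(s,t)\mapsto(|\Pi|,\theta)$ is a local diffeomorphism at each point $(s,0)$, since $\partial_t|\Pi|=2$, $\partial_s|\Pi|=0$ and $\partial_s\theta=-\kappa$ there. So $\mathcal D$ contains every $w$ with $\operatorname{Im}w=\gamma(s)$ and $\operatorname{Re}w$ sufficiently negative. As $\mathcal O$ is empty, no two values of $\gamma$ differ by $2\pi$.

By (10), $\arg g=-\gamma+\text{const}$ on $\mathbb R$, so $g$ is injective there. Moreover $|g|=1$ only on $\mathbb R$. Thus $g$ takes each value of modulus one at most once in $\mathbb C$. By Picard's theorem $g$ is rational, and it then has degree one.

After a real affine change of $z$, the pole of $g$ is at $-i$. So $E$ has exactly one zero, a simple one at $-i$. Since $g$ is bounded near $\infty$, the metric $|\omega|$ is complete there, and (O) shows that $E$ is a polynomial. Hence $E$ is a constant multiple of $z+i$. Multiplying $E$ by a constant only rotates and dilates the surface, so $\Sigma$ is a half-Enneper surface.

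**Case 2: $\mathcal O$ is nonempty.** By Lemma 9, the map $\Psi:p_1(w)\mapsto p_2(w)$ is an orientation-preserving local isometry with
$$X\circ\Psi=X+\delta e_3,\qquad g\circ\Psi=g,\qquad\theta\circ\Psi=\theta\pm2\pi,$$
where $\delta>0$ is constant. The surface $M$ is complete, simply connected and real analytic, so $\Psi$ extends to an isometry of $M=\mathbb C$. The first two identities persist by analyticity.

Thus $\Psi$ is a conformal automorphism of $\mathbb C$ without fixed points that preserves $\{|g|<1\}$. It is therefore a real translation. After scaling $z$, we have $\Psi(z)=z\pm2\pi$. The third identity holds on all of $\Sigma$, because $\theta\circ\Psi-\theta$ is continuous with values in $2\pi\mathbb Z$. Hence $\gamma$ changes by exactly $2\pi$ over one period.

The data $g$ and $dh$ descend to the variable $\zeta=e^{iz}\in\mathbb C\setminus\{0\}$. On the punctured unit disc $g$ is bounded, so it extends across $0$. On the unit circle it has modulus one and, by (10), degree one. So it is an automorphism of the disc. After a real translation of $z$ and a rotation about $L$,
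$$g=\frac{\zeta-a}{1-a\zeta},\qquad0\le a<1 .$$

The zeros of $dh$ are the zeros and poles of $g$, with the same orders. Therefore
$$dh=k(\zeta)\,(1-a\zeta)(1-a\zeta^{-1})\,dz,$$
where $k$ is holomorphic and zero-free on $\mathbb C\setminus\{0\}$ and positive on the unit circle. By (O) applied to $\omega$, the function $k$ is meromorphic at $0$. By reflection it is also meromorphic at $\infty$. So $k$ is a monomial, and positivity on the circle makes it constant.

Up to scale, these are the Weierstrass data of (2). Hence $\Sigma$ is similar to $\mathcal T_b$ with $b=2a/(1+a^2)$. ∎
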